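\documentclass[fleqn,a4paper,11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\T{\mathbb T}
\def\B{\mathbb B}
\def\cH{\mathcal H}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\eps{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\def\ls{\lesssim}
\def\Proof{\noindent{\bf Proof:} }
\def\End{\hfill$\square$\medskip}

\title{The energy-critical wave equation with spatial white noise potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the defocusing quintic wave equation with a spatial white noise
potential on the torus of dimension $3$ is almost surely globally well posed in
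its energy space. The main step is a Strichartz estimate without loss of
derivatives. It rests on the exponential change of unknown of \cite{HL,DW}, on
the scaling of the noise and on Gaussian concentration.
\end{abstract}

\noindent{\bf 2020 Mathematics Subject Classification}: 35L71, 35R60, 60H25.
\medskip

\noindent{\bf Key words}: Energy-critical wave equation, white noise,
Strichartz estimates.

\section{Introduction}

The subject of this paper is a nonlinear wave equation in dimension $3$, with
periodic boundary conditions and a potential given by a spatial white noise.
Such a potential models a medium whose disorder has a vanishing correlation
length. We take the quintic nonlinearity, which is the largest power controlled
by the energy. For a real unknown $u$, the equation is formally
$$
\partial_t^2u=\Delta u-(\xi+\infty)u-u^5,\quad x\in\T^3,\ t\in\R,
$$
where $\T^3=(\R/2\pi\mathbb Z)^3$ and $\xi$ is a real white noise. The infinite
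constant is the renormalization that turns $-\Delta+\xi+\infty$ into a
self-adjoint operator $\cH$, see \cite{AC} in dimension $2$ and
\cite{GUZ,Lab,MvZ} in dimension $3$.

We show that, almost surely, every initial datum of finite energy gives rise to
a global solution, unique in $L^5_{loc}(\R;L^{10})$. This solution is the limit
of the solutions driven by a mollified noise (Theorem \ref{t4}). No smallness or
additional smoothness is assumed. We also show that the linear flow satisfies
the same scale invariant $L^q_tL^r_x$ estimates as the free one, in the range
$q>4$ (Theorem \ref{t3}).

Without potential, the global theory is due to Grillakis \cite{Gri} and to
Shatah and Struwe \cite{SS}. Bounded domains are treated in \cite{BLP}. With a
white noise potential, the first dispersive result is that of Debussche and
Weber \cite{DW}, on the Schr\"odinger equation in dimension $2$. The cubic wave
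equation was then solved on $\T^3$ by Gubinelli, Ugurcan and Zachhuber
\cite{GUZ}, and on $\R^3$ by Zachhuber \cite{Z2}. The Sobolev embedding is
enough for that power, but not beyond it. Strichartz estimates with white noise
are proved in \cite{Z1} for the Schr\"odinger equation on tori, and in
\cite{MZ} for both equations on surfaces. They lose derivatives, which a
critical problem does not allow. To our knowledge, well-posedness in the energy
space was open in dimension $3$ for every power above three.

The obstacle is the following. A wave of frequency $N$ sees the noise as a
potential of size $N^{3/2}$, so that a pathwise comparison with the free flow
stops at time $N^{-1/2}$. Random cancellations extend it to time $N^{-\delta}$,
for any $\delta>0$, but no further: a time of order one is the mean free time of
the wave. We must show that the scattered wave does not refocus.

Two ideas are taken from \cite{DW}. The first is the change of unknown
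$u=e^Wv$, which goes back to \cite{HL} and makes the energy coercive. We apply
it to the frequencies of $W$ that lie above those of the wave. The second is
that a slowly diverging bound becomes useful once it is interpolated with a
bound that gains a power. Here the diverging bound is an $L^4$ estimate with a
loss $N^\delta$, and the gain comes from the symmetry of the noise. A small
dilation of space-time only changes the coupling constant, and the change of
unknown shows that this has almost no effect on the flow. A refocusing that is
likely at one time is therefore likely on a whole interval of times, which the
$L^4$ estimate forbids. Gaussian concentration then excludes it at all points
simultaneously.

Several other ingredients are borrowed. Matrix and Gaussian concentration were
applied to weakly random Schr\"odinger operators by Black, Drogin and
Hern\'andez \cite{BDH1,BDH2}. The passage from spectral clusters to Strichartz
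estimates follows \cite{BLP,MZ}, and the removal of a small loss by splitting a
kernel follows Bourgain \cite{B93}. For large data we use the induction on
energy of \cite{B99}, with Euclidean profiles as in \cite{BG,IP}. It replaces
the Morawetz identity, which would involve $\nabla W$.
\medskip

We write $\|\cdot\|_p$ for the norm of $L^p(\T^3)$, $\|\cdot\|_{p\to r}$ for
operator norms, $C^\alpha=B^\alpha_{\infty,\infty}$ and
$\la k\ra^2=1+|k|^2$. The paraproduct and the resonant product, built on the
partition of unity of \cite{BCD}, are denoted by $\prec$ and $\circ$. We fix
$\delta\in(0,10^{-3}]$ and $\kappa=\delta/4$. The constants hidden in $\ls$ and
$O(\cdot)$ are deterministic. They may depend on $\delta$, on fixed cut-off
functions and on the numbers $K,K'$ introduced below, but never on $\eps$ or on
the frequency.

\section{Preliminaries}

Let $\rho\ge0$ be smooth, even, supported in the unit ball and of integral one.
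For $0<\eps\le1$, set $\rho_\eps=\eps^{-3}\rho(\cdot/\eps)$ and
$\xi_\eps=\rho_\eps*\xi$. The regularized equation is
\begin{equation}\label{eq}
\partial_t^2u_\eps+\cH_\eps u_\eps+u_\eps^5=0,\qquad
\cH_\eps=-\Delta+\xi_\eps+C_\eps .
\end{equation}
Its energy contains the terms $\int|\nabla u_\eps|^2$ and
$\int(\xi_\eps+C_\eps)u_\eps^2$, which have no limit separately. As in
\cite{DW}, we combine them by a change of unknown. If $V$ and $W$ are smooth,
$u=e^Wv$ and $u'=e^Wv'$, then $\int(\nabla u\cdot\nabla u'+Vuu')$ equals
\begin{equation}\label{form}
Q(u,u')=\int e^{2W}\nabla v\cdot\nabla v'+\la Y,vv'\ra,
\end{equation}
with $Y=e^{2W}(V-\Delta W-|\nabla W|^2)$. In dimension $3$, the exponent $W$
needs two terms. Define
$$
X_1=-(1-\Delta)^{-1}\xi_\eps,\qquad
X_2=(1-\Delta)^{-1}(|\nabla X_1|^2-a_\eps),
$$
$$
X_3=\nabla X_1\cdot\nabla X_2,\qquad X_4=|\nabla X_2|^2-b_\eps,\qquad
X_5=X_1\circ X_3,
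$$
where $a_\eps=\E|\nabla X_1|^2$ and $b_\eps=\E|\nabla X_2|^2$. We choose
$C_\eps=a_\eps+b_\eps$, and we measure $\Xi_\eps=(X_1,\dots,X_5)$ in the norm of
$$
\mathcal X=C^{\frac12-\kappa}\times C^{1-\kappa}\times C^{-\frac12-\kappa}
\times C^{-\kappa}\times C^{-\kappa}.
$$
Objects of this kind are constructed in \cite{CC,GUZ}. We include a proof because
we need their dependence on $\eps$.

\begin{Lemma}\label{l21}
The family $\Xi_\eps$ is bounded in $L^2(\Omega;\mathcal X)$ and converges there
to a limit $\Xi_0$ as $\eps\to0$. For $1\le\mu\le2$,
$$
\E\|\Xi_{\eps/\mu}-\Xi_\eps\|^2\ls(\mu-1)^2,\qquad
|a_{\eps/\mu}-\mu a_\eps|+|b_{\eps/\mu}-b_\eps|\ls1 .
$$
\end{Lemma}
\Proof
We use two standard facts, see \cite{MWX}. First, if a stationary field $\tau$
in a finite sum of Wiener chaoses satisfies
$\E|\hat\tau(k)|^2\le D^2\la k\ra^{-3-2\alpha}$, then
$\E\|\tau\|_{C^{\alpha'}}^2\ls D^2$ for $\alpha'<\alpha$. Second,
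$$
\sum_{k_1+k_2=k}\la k_1\ra^{-\alpha}\la k_2\ra^{-\alpha'}\ls
\la k\ra^{3-\alpha-\alpha'}\quad\mbox{if }\alpha,\alpha'<3<\alpha+\alpha',
$$
and $\alpha+\alpha'>3$ suffices if the sum is restricted to
$\la k_1\ra\simeq\la k_2\ra$. A sign $+$ in an exponent stands for an
arbitrarily small loss. We show that $\E|\hat X_j(k)|^2$ is bounded, for
$j=1,\dots,5$, by constants times
$$
\la k\ra^{-4},\quad\la k\ra^{-5},\quad\la k\ra^{-2+},\quad\la k\ra^{-3+},\quad
\la k\ra^{-3+}.
$$
Put $x_k=\la k\ra^{-2}\hat\rho(\eps k)$, an even function of $k$. The first two
bounds follow from $\hat X_1(k)=-x_k\hat\xi(k)$ and
$$
\hat X_2(k)=-\la k\ra^{-2}\sum_{k_1+k_2=k}k_1\cdot k_2
:\!\hat X_1(k_1)\hat X_1(k_2)\!:.
$$
We expand $X_3,X_4,X_5$ by Wick's formula. The terms without contraction are
bounded by the convolution inequality, in its restricted form for $X_5$. We list
the others, omitting numerical factors.

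In $X_3$ there is one contraction, equal to $c(k)\hat X_1(k)$ with
$$
c(k)=\sum_px_p^2\,(p\cdot k)\,\frac{p\cdot(p+k)}{\la p+k\ra^2}.
$$
For $k\ne0$ and $|p|>2|k|$, the fraction is $1+O(|k|/|p|)$, and the term $1$
contributes nothing by oddness. The range $|p|\le2|k|$ is estimated directly.
Hence $|c(k)|\ls|k|$, which is the required bound.

In $X_4$, the double contraction is $b_\eps$. The single one has the form
\begin{equation}\label{gamma}
\sum_{k_1+k_2=k}\Gamma(k_1,k_2):\!\hat X_1(k_1)\hat X_1(k_2)\!:,\qquad
|\Gamma|\ls(\la k_1\ra\la k_2\ra)^{\frac12+}.
\end{equation}
Indeed
$|\Gamma|\ls|k_1||k_2|\sum_p\la p\ra^{-2}\la p+k_1\ra^{-1}\la p-k_2\ra^{-1}$, and
we apply the Cauchy--Schwarz inequality. Any expression \eqref{gamma} has second
moment $O(\la k\ra^{-3+})$.

In $X_5$, the contraction internal to $X_3$ gives a Wick product, which is
bounded like the term without contraction. Let $\varpi$ be the symbol of $\circ$.
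Then $\varpi(-p,p+k)$ vanishes unless $\la p\ra\gtrsim\la k\ra$, and equals $1$
for $|p|\ge C|k|$. Contracting the outer factor $X_1$ with $\nabla X_1$ gives
$\hat X_2(k)\sum_p\varpi(-p,p+k)x_p^2\,p\cdot k$, and the sum is $O(|k|)$ by
oddness. Contracting it with a factor inside $X_2$ gives \eqref{gamma}, since
$$
|\Gamma|\ls|k_1||k_2|\sum_{\la p\ra\gtrsim\la k\ra}\la p\ra^{-3}\la p+k_2\ra^{-1}
\ls|k_1||k_2|\max(\la k\ra,\la k_2\ra)^{-1+}.
$$
Finally, $X_1(0)$ and $\nabla X_1(0)$ are independent, so that
$$
\E X_5=\E(X_1X_3)=-\tfrac12\E(X_1^2\Delta X_2)=-\tfrac12\E(X_1^2X_2).
$$
The last expectation is an absolutely convergent sum, uniformly in $\eps$.

After the two cancellations by oddness, all these bounds are absolute, and $\eps$
enters only through bounded factors $\hat\rho(\eps\,\cdot)$. Dominated
convergence gives the limit. The bound on $\Xi_{\eps/\mu}-\Xi_\eps$ follows from
\begin{equation}\label{rho}
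|\hat\rho(\eps k/\mu)-\hat\rho(\eps k)|\ls(\mu-1)\min(\eps|k|,(\eps|k|)^{-1}).
\end{equation}
The Green function $G$ of $1-\Delta$ is $(4\pi|x|)^{-1}+O(1)$, hence
$a_\eps=G*\rho_\eps*\rho_\eps(0)+O(1)=c_\rho\eps^{-1}+O(1)$. Lastly,
$|b_{\eps/\mu}-b_\eps|\ls\sum_k\la k\ra^{-3}|\hat\rho(\eps k/\mu)-\hat\rho(\eps k)|$,
which is bounded by \eqref{rho}.
\End

We shall have to vary the strength $\sigma$ of the noise.

\begin{Lemma}\label{l22}
There is a map $(\sigma,\Xi)\mapsto(W,Y)$ from $\R\times\mathcal X$ to
$C^{\frac12-\kappa}\times C^{-\frac34}$, Lipschitz on bounded sets, with
$W=\sigma X_1+\sigma^2X_2$, such that for $\Xi=\Xi_\eps$, $\eps>0$,
\eqref{form} is the form of
$-\Delta+\sigma\xi_\eps+\sigma^2a_\eps+\sigma^4b_\eps$.
\end{Lemma}
\Proof
Since $\Delta X_1=X_1+\xi_\eps$ and $\Delta X_2=X_2-|\nabla X_1|^2+a_\eps$, we
must take
$$
Y=-e^{2W}(W+\sigma^4X_4)-2\sigma^3e^{2\sigma^2X_2}\,(fX_3),\qquad
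f=e^{2\sigma X_1}.
$$
Only $f\circ X_3$ is not covered by the usual product rules. By
\cite[Lemmas 2.4 and 2.6]{GIP}, the remainder $r=f-2\sigma f\prec X_1$ belongs to
$C^{1-2\kappa}$, and the commutator
$(f\prec X_1)\circ X_3-f(X_1\circ X_3)$ extends to a map $\mathcal C$ with values
in $C^{\frac12-3\kappa}$. Both are Lipschitz on bounded sets. We set
$f\circ X_3=2\sigma(fX_5+\mathcal C)+r\circ X_3$.
\End

By duality and interpolation,
\begin{equation}\label{Y}
|\la Y,f\ra|\ls\|Y\|_{C^{-3/4}}\|f\|_1^{1/4}\|f\|_{W^{1,1}}^{3/4}.
\end{equation}
Thus, for any pair $(W,Y)$, the form $Q$ is closed and bounded below on
$\cD=e^WH^1$, which we norm by $\|e^{-W}u\|_{H^1}$. It defines a self-adjoint
operator $\cH$ with compact resolvent. The pair $(W_\eps,Y_\eps)$ associated with
$(1,\Xi_\eps)$ gives $\cH_\eps$. For $\eps=0$ this is the definition of the
renormalized operator $\cH_0$.

Given $K$, let $\B$ be a ball centered at $(0,0)$ that contains all pairs with
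$1\le\sigma\le2$ and $\|\Xi\|\le K+1$. We fix a large number $m=m(K)$ and set
$$
A=(\cH+m)^{1/2},\qquad A_*=(-\Delta)^{1/2}.
$$
For pairs in $\B$ we have $A\ge1$ and
$\|u\|_6\ls\|e^{-W}u\|_{H^1}\simeq\|Au\|_2$.

We now restrict the change of unknown to high frequencies. Let $P_L$ be a smooth
Fourier cut-off at scale $L\ge1$, with an even symbol equal to $1$ for $|k|\le8L$
and to $0$ for $|k|\ge16L$. Put $W_\flat=P_LW$, $W_\sharp=W-W_\flat$ and
$J=e^{W_\sharp}$. Then
\begin{equation}\label{W}
\|W_\sharp\|_\infty\ls L^{-\frac12+\kappa},\quad
\|\nabla W_\flat\|_\infty\ls L^{\frac12+\kappa},\quad
\|\Delta W_\flat\|_\infty\ls L^{\frac32+\kappa}.
\end{equation}
For real $v,v'\in H^1$ and $z\in\R$, expanding \eqref{form} gives
\begin{equation}\label{split}
Q(Jv,Jv')-z\int J^2vv'=\int(\nabla v\cdot\nabla v'-zvv')+R_1+\dots+R_5,
\end{equation}
where
$$
R_1=\int\Delta W_\flat\,vv',\qquad
R_2=\int(J^2-1)(\nabla v\cdot\nabla v'-zvv'),
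$$
$$
R_3=-\int(J^2-1)\nabla W_\flat\cdot\nabla(vv'),\quad
R_4=\int J^2|\nabla W_\flat|^2vv',\quad R_5=\la Y,e^{-2W_\flat}vv'\ra .
$$

\begin{Lemma}\label{l23}
Let $A,A'$ correspond to two pairs of $\B$ at distance $d$, and let
$\theta\in C_c^\infty(0,\infty)$. For $N\ge1$ and $t\in\R$,
$$
\|\theta(A/N)e^{itA}-\theta(A'/N)e^{itA'}\|_{2\to2}\ls
d\,(1+N|t|)N^{-\frac12+\kappa}.
$$
The same bound holds with $A'=A_*$ and $d=1$.
\end{Lemma}
\Proof
Take $L^2=N^2+m$ and $z=-L^2$ in \eqref{split}, and give $H^1$ the norm
$(\|\nabla v\|_2^2+L^2\|v\|_2^2)^{1/2}$. By \eqref{Y} and \eqref{W}, the form
$R_1+\dots+R_5$ has norm $O(L^{-1/2+\kappa})$, which is less than $1/2$ if $m$ is
large. The same estimates show that this form, and $J$ in $L^\infty$, change by
$O(dL^{-1/2+\kappa})$ from one pair to the other. If $B:H^1\to H^{-1}$ is the
operator of the form \eqref{split}, then $(\cH+L^2)^{-1}=JB^{-1}J$. Hence
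$$
\|(1+A^2/N^2)^{-1}-(1+A'^2/N^2)^{-1}\|_{2\to2}\ls dN^{-\frac12+\kappa}.
$$
For bounded self-adjoint operators,
$\|g(S)-g(S')\|\ls\|S-S'\|\int|s\hat g(s)|ds$. This proves the case $t=0$. In
general we write $\theta(A/N)e^{itA}=\theta(A/N)e^{itN\theta_1(A/N)}$, where
$\theta_1\in C_c^\infty(0,\infty)$ is real and $\theta_1(x)=x$ on the support of
$\theta$, and we use $\|e^{iS}-e^{iS'}\|\le\|S-S'\|$.

Finally, by the spectral theorem, adding a constant $c$ to $A^2$ changes
$\theta(A/N)e^{itA}$ by
\begin{equation}\label{const}
O\big(|c|(N^{-2}+|t|N^{-1})\big),
\end{equation}
as long as the operator stays nonnegative. The last assertion follows by
comparison with the pair $(0,0)$.
\End

The proof also shows that $\cH_\eps\to\cH_0$ in the norm resolvent sense, in
probability.

\begin{Lemma}\label{l24}
For pairs in $\B$, $N\ge1$ and $1\le p\le r\le\infty$,
$\|e^{-A^2/N^2}\|_{p\to r}\ls N^{\frac3p-\frac3r}$.
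\end{Lemma}
\Proof
The distribution $Y$ is a constant plus the divergence of a $C^{1/4}$ field.
Hence a ground state $e^Wg$ of $\cH$, with $g\ge0$ and eigenvalue
$\lambda_1=O(1)$, is given by a divergence form elliptic equation with H\"older
coefficients. By the Harnack inequality and Schauder theory
\cite[Chapter 8]{GT}, $g\in C^1$ and we may normalize it so that $g\simeq1$.
Testing the equation with $gv^2$ gives, for $u=e^Wgv$,
$$
Q(u,u)-\lambda_1\|u\|_2^2=\int e^{2W}g^2|\nabla v|^2 .
$$
This is a Dirichlet form whose weight is bounded above and below. Its semigroup
is a contraction on each weighted $L^p$ space. By Nash's inequality, it maps
$L^1$ to $L^\infty$ with norm $O(s^{-3/2})$ at time $s\le1$, see
\cite[Section 2.4]{Dav}. We conclude by interpolation.
\End

\section{The linear case}

We study the group $e^{itA}$ associated with $\cH_\eps$, first for $\eps>0$. For
an integer $\lambda\ge1$, let
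$$
w_\lambda(k)=\lambda^{1+\delta}+\big||k|^2-\lambda^2\big| .
$$
Let $M_\lambda$ be the Hermitian matrix indexed by $|k|,|k'|\le40\lambda$ with
entries
$\widehat{P_\lambda\xi_\eps}(k-k')\,w_\lambda(k)^{-1/2}w_\lambda(k')^{-1/2}$.
We work on the translation invariant event
$$
G_\eps=\{\|\Xi_\eps\|\le K\ \mbox{ and }\ \|M_\lambda\|\le K\lambda^{-\delta/4}
\mbox{ for all }\lambda\}.
$$

\begin{Lemma}\label{l31}
As $K\to\infty$, $\P(G_\eps)\to1$ uniformly in $\eps\in(0,1]$.
\end{Lemma}
\Proof
A centered Gaussian Hermitian matrix $M$ of size $n$ satisfies
$\P(\|M\|\ge s)\le2n\exp(-s^2/(2\|\E M^2\|))$, see \cite[Theorem 1.2]{Tr}. The
matrix $\E M_\lambda^2$ is diagonal. A shell of radius $O(\lambda)$ and width one
contains $O(\lambda^2)$ lattice points, so that
$$
\|\E M_\lambda^2\|\ls\lambda^{-1-\delta}\sum_{|k|\le40\lambda}w_\lambda(k)^{-1}
\ls\lambda^{-\delta}\ln(2\lambda).
$$
We take $s=K\lambda^{-\delta/4}$, sum over $\lambda$ and use Lemma \ref{l21}.
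\End

On this event the free $L^4$ estimates survive, with a small loss.

\begin{Proposition}\label{p32}
On $G_\eps$, if $N\ge1$ and $f=1_{[N/8,8N]}(A)f$, then on the time interval
$[-2,2]$
$$
\|e^{itA}f\|_{L^4_xL^2_t}\ls N^{\frac14+\delta}\|f\|_2,\qquad
\|e^{itA}f\|_{L^4_{t,x}}\ls N^{\frac12+\delta}\|f\|_2 .
$$
\end{Proposition}
\Proof
We first prove that, for integers $\lambda\ge1$,
\begin{equation}\label{cluster}
\|1_{[\lambda-2,\lambda+2]}(A)\|_{2\to4}\ls\lambda^{\frac14+\delta}.
\end{equation}
By the Sobolev embedding we may assume that $\lambda$ is large. Take $L=\lambda$
and $z=\lambda^2$ in \eqref{split}, and let
$|v|_\lambda^2=\sum w_\lambda(k)|\hat v(k)|^2$. Then
$$
\|\nabla v\|_2+\lambda\|v\|_2\ls\lambda^{\frac{1-\delta}2}|v|_\lambda ,
$$
and the power of $\lambda$ on the right can be dropped if $\hat v$ vanishes for
$|k|\le4\lambda$. We claim that
\begin{equation}\label{Rj}
|R_j|\ls\lambda^{-\delta/4}|v|_\lambda|v'|_\lambda,\qquad j=1,\dots,5.
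\end{equation}
Assume $|v|_\lambda=|v'|_\lambda=1$. By \eqref{Y} and \eqref{W}, $R_3$ and $R_4$
are $O(\lambda^{2\kappa-\delta})$ and $R_5$ is $O(\lambda^{-1/4})$.

In $R_2$, write $J^2-1=2W_\sharp+O(\lambda^{-1+2\kappa})$. The remainder
contributes $O(\lambda^{2\kappa-\delta})$. Since $W_\sharp$ has no frequency
below $8\lambda$, it only sees products in which $v$ or $v'$ has frequency above
$4\lambda$. It thus contributes $O(\lambda^{\kappa-\delta/2})$.

In $R_1$, we have $\Delta W_\flat=P_\lambda\xi_\eps+O(\lambda^{1+\kappa})$,
because $X_2\in C^{1-\kappa}$. The remainder contributes
$O(\lambda^{\kappa-\delta})$. The part of $\int P_\lambda\xi_\eps\,vv'$ in which
both frequencies are at most $40\lambda$ is controlled by $\|M_\lambda\|$. In the
rest both exceed $24\lambda$, and the contribution is
$O(\lambda^{3/2+\kappa}\lambda^{-2})$. This proves \eqref{Rj}.

Let $\psi$ be real and in the range of the projector in \eqref{cluster}, so that
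$\|(\cH_\eps-\lambda^2)\psi\|_2\ls\lambda\|\psi\|_2$. Take $v=J^{-1}\psi$ and
$\hat v'(k)={\rm sign}(|k|^2-\lambda^2)\hat v(k)$ in \eqref{split}. We get
$$
|v|_\lambda^2\ls\lambda^{-\delta/4}|v|_\lambda^2+\lambda^{1+\delta}\|\psi\|_2^2,
$$
and the first term on the right is absorbed. By Sogge's theorem \cite{So},
$\|1_{[j,j+1)}(A_*)\|_{2\to4}\ls\la j\ra^{1/4}$. Summing over $j$ by the
Cauchy--Schwarz inequality,
$$
\|v\|_4^2\ls|v|_\lambda^2\sum_{j\ge0}
\frac{\la j\ra^{1/2}}{\lambda^{1+\delta}+|j^2-\lambda^2|}
\ls\lambda^{\frac12+\delta}\ln\lambda\ \|\psi\|_2^2 .
$$
This gives \eqref{cluster}.

Now let $\zeta$ be a Schwartz function with $|\zeta|\ge1$ on $[-2,2]$ and
$\hat\zeta$ supported in $[-1,1]$. The Fourier transform in time of
$\zeta(t)e^{itA}f$ is $\hat\zeta(\tau-A)f$. By the Plancherel and Minkowski
inequalities and \eqref{cluster},
$$
\|\zeta e^{itA}f\|_{L^4_xL^2_t}^2\ls\int\|\hat\zeta(\tau-A)f\|_4^2\,d\tau
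\ls N^{\frac12+2\delta}\|f\|_2^2 .
$$
The second estimate follows from Bernstein's inequality in time, since
$|\tau|\ls N$ on the support of the transform.
\End

To remove the loss we look at the kernel of the flow. Fix
$\beta\in C_c^\infty(1/4,4)$, real and equal to $1$ on $[1/2,2]$. Fix also a
nonzero, smooth, even function $\chi\ge0$ supported in $\{|x|\le1/2\}$. For real
$N\ge1$ set
$$
\chi_{N,x}=N^{3/2}\chi(N(\cdot-x)),\qquad U_N(t)=\beta(A/N)e^{itA},
$$
$$
\Phi_N(t,x,y)=\la\chi_{N,x},U_N(t)\chi_{N,y}\ra .
$$
The trivial bound is $|\Phi_N|\ls1$. The next result, where the scaling of the
noise is used, gains a power with probability one half. From now on $K$ is so
large that $\P(G_\eps)\ge9/10$ for all $\eps$.

\begin{Proposition}\label{p33}
There is $N_1$, independent of $\eps\in(0,1]$, such that for $N\ge N_1$,
$N^{-2/3}\le|t|\le1$ and $x,y\in\T^3$,
$$
\P\big(G_\eps\cap\{|\Phi_N(t,x,y)|\le N^{-1/20}\}\big)\ge\tfrac12 .
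$$
\end{Proposition}
\Proof
By translation invariance we take $y=0$. For a smooth real potential $V$ and
$L\in[N/2,N]$, let $F^V_L(\tau,x)=\la\chi_{L,x},u(\tau)\ra$, where
$$
\partial_\tau^2u=\Delta u-Vu,\qquad u(0)=\chi_{L,0},\quad\partial_\tau u(0)=0 .
$$
Let $b$ be the Schwartz function such that $\int b(s)e^{isa}ds=2\beta(a)$. For
$a\ge0$ we have $\int b(s)\cos((t+s/L)a)ds=\beta(a/L)e^{ita}$. Consequently, when
$-\Delta+V\ge0$, the quantity
$$
\Psi_L^V(t,x)=\int_{|s|\le N/2}b(s)F_L^V(t+s/L,x)\,ds
$$
differs by $O(N^{-1})$ from $\Phi_L(t,x,0)$ built with $A^2=-\Delta+V$. From now
on $V=\xi_\eps+C_\eps+m$. If $x$ is at distance at least $2$ from $0$, then
$\Psi_N^V(t,x)=0$ by finite speed of propagation and the result follows. We thus
regard $x$ as a point of $\R^3$ with $|x|<2$. Let
$$
s_0=N^{-3/4}/|t|\le N^{-1/12}.
$$

We first choose a good dilation. Since $\|\chi_{N,x}\|_{4/3}\ls N^{-3/4}$,
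Proposition \ref{p32} gives, on $G_\eps$,
$$
\int_{-2}^2\sup_{x'}|\Phi_N(t',x',0)|^4dt'\ls N^{-1+4\delta}.
$$
As $\mu$ runs over $[1,1+s_0]$, the time $\mu t$ runs over an interval of length
$N^{-3/4}$. By Fubini's theorem there is a deterministic $\mu\in[1,1+s_0]$ with
$$
\E\big(1_{G_\eps}|\Phi_N(\mu t,\mu x,0)|^4\big)\ls N^{-\frac14+4\delta}.
$$
Replacing $\Phi_N$ by $\Phi_{N/\mu}$ costs $O(s_0)$. By Markov's inequality,
\begin{equation}\label{small}
|\Psi^V_{N/\mu}(\mu t,\mu x)|\ls N^{-\frac1{16}+\delta}
\quad\mbox{with probability at least }8/10 .
\end{equation}

Next we rescale. If $u$ solves the wave equation with potential $V$ and datum
$\chi_{N/\mu,0}$, then $\mu^{3/2}u(\mu\,\cdot,\mu\,\cdot)$ solves it with
potential $\mu^2V(\mu\,\cdot)$ and datum $\chi_{N,0}$. For rescaled times
$|\tau|\le3/2$ and $N$ large, both solutions are supported in $\{|x|<2\}$, and
they depend on the potential only there. In this ball the periodic field
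$\xi_\eps$ has covariance $\rho_\eps*\rho_\eps$. On the rescaled ball,
$\mu^2\xi_\eps(\mu\,\cdot)$ therefore has the law of
$\sqrt\mu\,\xi_{\eps/\mu}$. It follows that $\Psi^V_{N/\mu}(\mu t,\mu x)$ has the
same law as $\Psi_N^{V'}(t,x)$, where
$$
V'=\sqrt\mu\,\xi_{\eps/\mu}+\mu^2(C_\eps+m).
$$
So $\Psi_N^{V'}(t,x)$ satisfies \eqref{small} too.

Finally we compare $V'$ with $V$. Let $\cH'$ be the operator associated with
$(\sqrt\mu,\Xi_{\eps/\mu})$ in Lemma \ref{l22}. Then $-\Delta+V'=\cH'+m+c$ with
$$
c=\mu(\mu a_\eps-a_{\eps/\mu})+\mu^2(b_\eps-b_{\eps/\mu})+(\mu^2-1)m .
$$
By Lemma \ref{l21}, $|c|\ls1$, and $c$ is bounded below independently of $m$. By
the same lemma, there is a subset of $G_\eps$ of probability at least $8/10$ on
which $\|\Xi_{\eps/\mu}-\Xi_\eps\|\ls s_0$. On this subset the pairs of $\cH'$
and $\cH_\eps$ lie in $\B$, at distance $O(s_0)$, and $-\Delta+V'\ge0$ since $m$
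is large. Lemma \ref{l23} and \eqref{const} give
$$
|\Psi_N^{V'}(t,x)-\Phi_N(t,x,0)|\ls s_0(1+N|t|)N^{-\frac12+\kappa}+N^{-1}
\ls N^{-\frac14+\kappa}.
$$
This bound and \eqref{small} for $\Psi_N^{V'}$ hold together with probability at
least $6/10$. We conclude because $\frac1{16}-\delta>\frac1{20}$.
\End

Concentration makes this estimate uniform in $(t,x,y)$, and lets us reach
$\eps=0$.

\begin{Proposition}\label{p34}
For every $\eta>0$ there are $K,K'$ with the following property. For each
$\eps\in[0,1]$ there is an event $\Omega_\eps$ of probability at least $1-\eta$
on which $\|\Xi_\eps\|\le K$ and, for all $N\in\{1,2,4,\dots\}$,
\begin{equation}\label{L4}
\|U_N(t)f\|_{L^4([-2,2]\times\T^3)}\le K'N^{\frac12+\delta}\|f\|_2,
\qquad f\in L^2,
\end{equation}
\begin{equation}\label{Phi}
\sup_{x,y}|\Phi_N(t,x,y)|\le K'\big((1+N|t|)^{-1}+N^{-1/20}\big),\qquad|t|\le1 .
\end{equation}
\end{Proposition}
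\Proof
Let first $\eps>0$ and choose $K$ with $\P(G_\eps)\ge1-\eta/2$. On $G_\eps$,
\eqref{L4} is given by Proposition \ref{p32}. For $|t|\le1$, the free flow
satisfies the classical estimate
$\|\beta(A_*/N)e^{itA_*}\|_{1\to\infty}\ls N^3(1+N|t|)^{-1}$. With Lemma
\ref{l23}, this proves \eqref{Phi} for $|t|\le N^{-2/3}$.

Consider two realizations $\xi,\xi'\in G_\eps$ with $\xi'-\xi\in L^2$. Then
$A'^2-A^2=f$, where $f=\rho_\eps*(\xi'-\xi)$. We claim that, for $|t|\le1$,
\begin{equation}\label{lip}
\|U_N'(t)-U_N(t)\|_{2\to2}\ls N^{-\frac12+2\delta}(1+\|\xi'-\xi\|_2).
\end{equation}
Let $\tilde\beta\in C_c^\infty(1/8,8)$ be real and equal to $1$ on the support of
$\beta$. By Lemma \ref{l23} at $t=0$, up to an error $O(N^{-1/2+\kappa})$ the
difference in \eqref{lip} equals
$$
\beta(A/N)(e^{itA'}-e^{itA})\tilde\beta(A'/N)
$$
$$
=i\int_0^\infty\!\!\int_0^t\beta(A/N)e^{i(t-s)A-\tau A}\,f\,
e^{isA'-\tau A'}\tilde\beta(A'/N)\,ds\,d\tau .
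$$
This identity is checked on eigenfunctions: if $A\psi=a\psi$ and
$A'\psi'=a'\psi'$, then $(a'^2-a^2)\la\psi,\psi'\ra=\la\psi,f\psi'\ra$. We test
it against two functions of $L^2$, apply the Cauchy--Schwarz inequality in $s$
and H\"older's inequality in $x$, and use the first bound of Proposition
\ref{p32} for $A$ and $A'$. The norm of the integral is at most a constant times
$\|f\|_2N^{1/2+2\delta}\int_0^\infty e^{-\tau N/4}d\tau$. This proves
\eqref{lip}.

Fix $(t,x,y)$ as in Proposition \ref{p33} and let $S$ be the event appearing
there. Since $\P(S)\ge1/2$, the Gaussian isoperimetric inequality \cite{Bor}
states that, outside a set of probability $e^{-r^2/2}$, the noise is the sum of
an element of $S$ and of a function of $L^2$ norm at most $r$. We take
$r=N^{1/10}$. By \eqref{lip}, for $N$ large,
$$
\P\big(G_\eps\cap\{|\Phi_N(t,x,y)|>2N^{-1/20}\}\big)\le\exp(-N^{1/5}/2).
$$
The function $\Phi_N$ is Lipschitz in $(t,x,y)$ with constant $O(N)$, so it is
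enough to control it on a grid of $O(N^{14})$ points. Summing the probabilities
over the grid and over dyadic $N\ge N_2$, we get less than $\eta/2$ if $N_2$ is
large. For $N<N_2$ we use $|\Phi_N|\ls1$. This defines $\Omega_\eps$ for
$\eps>0$.

For $\eps=0$, choose $\eps_n\to0$ such that $\Xi_{\eps_n}\to\Xi_0$ almost surely.
Let $\Omega_0$ be the set where this convergence holds and infinitely many
$\Omega_{\eps_n}$ occur. Then $\P(\Omega_0)\ge1-\eta$. By Lemma \ref{l23} the
operators $U_N(t)$ converge in norm, so \eqref{L4} and \eqref{Phi} pass to the
limit.
\End

\begin{Corollary}\label{c35}
On $\Omega_\eps$, $\eps\in[0,1]$, for $\theta\in C_c^\infty(1/2,2)$, dyadic $N$
and $|t|\le1$,
$$
\|\theta(A/N)e^{itA}\|_{4/3\to4}\ls N^{3/2}\big((1+N|t|)^{-1/2}+N^{-1/40}\big).
$$
\end{Corollary}
\Proof
Write the operator as $\theta(A/N)U_N(t)\tilde\theta(A/N)$, where
$\tilde\theta\in C_c^\infty(1/2,2)$ equals $1$ on the support of $\theta$. The
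difference $\theta(A/N)-\theta(A_*/N)$ has norm $O(N^{-1/2+\kappa})$ on $L^2$,
and $O(N)$ from $L^2$ to $L^6$. Its norm from $L^2$ to $L^4$ is thus
$O(N^{3/4-1/10})$. Using this and the dual bound, we replace both outer factors
by the free ones at the cost $O(N^{3/2-1/10})$.

Let $S_N$ be the convolution by $N^3\chi(N\cdot)$. Since $\hat\chi>0$ on
$\{|k|\le2\}$, each free factor is the product of $S_N$ and of a Fourier
multiplier that is uniformly bounded on all $L^p$. The operator $S_NU_N(t)S_N$ is
uniformly bounded on $L^2$ and has kernel $N^3\Phi_N$. We conclude by
\eqref{Phi} and interpolation.
\End

We can now interpolate the loss of \eqref{L4} against the gain of Corollary
\ref{c35}. We write $u[t]=(u(t),\partial_tu(t))$, and we equip
$\cE=\cD\times L^2$ with the norm $(\|Au_0\|_2^2+\|u_1\|_2^2)^{1/2}$.

\begin{Theorem}\label{t3}
Let $4<q\le\infty$, $\frac1q+\frac3r=\frac12$, $T>0$, and take
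$\delta\le(q-4)/320$. On $\Omega_\eps$, $\eps\in[0,1]$, the solutions of
$\partial_t^2u+A^2u=F$ on an interval $I$ with $0\in I\subset[-T,T]$ satisfy
\begin{equation}\label{str}
\sup_{t\in I}\|u[t]\|_\cE+\|u\|_{L^q(I;L^r)}\le
C\big(\|u[0]\|_\cE+\|F\|_{L^1(I;L^2)}\big),
\end{equation}
with $C$ depending only on $q,T,\delta,K,K'$. In particular, almost surely,
\eqref{str} holds with a finite random constant for the equation
$\partial_t^2u+\cH_0u=F$, for all such $q,r,T$.
\end{Theorem}
\Proof
The case $q=\infty$ is the energy inequality, so let $q<\infty$. Let
$\theta\in C_c^\infty(1/2,2)$ be real and consider, for $t\in[0,1]$,
$$
\mathcal TF(t)=\int_0^1\theta^2(A/N)e^{i(t-s)A}F(s)\,ds .
$$
Split $\mathcal T=\mathcal T_1+\mathcal T_2$ according to whether $|t-s|$ is
smaller or larger than $N^{-19/20}$. Let $\|\cdot\|_{(p)}$ be the operator norm
from $L^{p'}_tL^{4/3}_x$ to $L^p_tL^4_x$. By Corollary \ref{c35} and Young's
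inequality,
$$
\|\mathcal T_1\|_{(q)}\ls N^{\frac32-\frac2q},\qquad
\|\mathcal T_1\|_{(4)}\ls N\sqrt{\ln(2N)},\qquad
\|\mathcal T_2\|_{(\infty)}\ls N^{\frac32-\frac1{40}} .
$$
By \eqref{L4} and duality, $\|\mathcal T\|_{(4)}\ls N^{1+2\delta}$, so the same
holds for $\mathcal T_2$. Interpolation gives
$$
\|\mathcal T_2\|_{(q)}\ls N^{\frac32-\frac2q+\frac{8\delta}q-\frac{q-4}{40q}}
\le N^{\frac32-\frac2q}.
$$
By the $TT^*$ argument, $\theta(A/N)e^{itA}$ maps $L^2$ to $L^q([0,1];L^4)$ with
norm $O(N^{3/4-1/q})$. We apply this to $e^{x^2}\theta(x)$ and use Lemma
\ref{l24}. For $4\le p\le\infty$, the function $u_N=\theta(A/N)e^{itA}f$ thus
satisfies
$$
\|u_N\|_{L^qL^p}\ls N^{\frac32-\frac3p-\frac1q}\|f_N\|_2,\qquad
f_N=1_{[N/2,2N]}(A)f .
$$
Choose $\theta$ so that $\sum_N\theta(\cdot/N)=1$ on $[1,\infty)$, and
$p_1>r>p_2\ge4$ with $\frac1{p_1}+\frac1{p_2}=\frac2r$. With
$\gamma=\frac3r-\frac3{p_1}>0$,
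$$
\|e^{itA}f\|_{L^qL^r}^2\le2\sum_{M\le N}\|u_M\|_{L^qL^{p_1}}\|u_N\|_{L^qL^{p_2}}
\ls\sum_{M\le N}\Big(\frac MN\Big)^{\gamma}M\|f_M\|_2\,N\|f_N\|_2 .
$$
The right hand side is $O(\|Af\|_2^2)$ by Schur's test. Translation in time,
Duhamel's formula and Minkowski's inequality give \eqref{str}. For the last
assertion, we move $mu$ to the right hand side, use Gronwall's lemma, and let
$\eta$ and $\delta$ tend to zero along sequences.
\End

\section{The nonlinear equation}

We take $\delta=10^{-3}$ and fix $\eps\in[0,1]$ and a realization in
$\Omega_\eps$. The equation is written as
\begin{equation}\label{nlw}
\partial_t^2u+A^2u=G(u),\qquad G(u)=mu-u^5 .
\end{equation}
Let $S(I)=L^5(I;L^{10})$ and $S'(I)=L^{9/2}(I;L^{54/5})$. Theorem \ref{t3}
applies to both spaces, and
\begin{equation}\label{interp}
\|u\|_{S(I)}\le\|u\|_{L^\infty(I;L^6)}^{1/10}\|u\|_{S'(I)}^{9/10}.
\end{equation}
A solution on a compact interval $I$ is a function $u\in S(I)$ with
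$u[\cdot]\in C(I;\cE)$ that satisfies Duhamel's formula. We have
\begin{equation}\label{G}
\|G(u)-G(u')\|_{L^1(I;L^2)}\ls
\big(|I|^{4/5}+\|u\|_{S(I)}^4+\|u'\|_{S(I)}^4\big)\|u-u'\|_{S(I)} .
\end{equation}
By \eqref{str} and the contraction principle, each datum in $\cE$ has a unique
local solution, and it can be continued as long as its $S$ norm is finite. Since
$u^5\in L^1L^2$, the quantity
$$
E(u[t])=\tfrac12\|u[t]\|_\cE^2+\tfrac16\|u(t)\|_6^6
$$
has derivative $m\la u,\partial_tu\ra$. Hence the transformed energy
$E-\frac m2\|u\|_2^2$ is conserved, and $E(u[t])\le e^{m|t|}E(u[0])$.

\begin{Lemma}\label{l41}
Let $0\in I\subset[-T,T]$ and $\partial_t^2\tilde u+A^2\tilde u=G(\tilde u)+e$ on
$I$, with $\|\tilde u\|_{S(I)}\le M$. If
$d=\|u[0]-\tilde u[0]\|_\cE+\|e\|_{L^1(I;L^2)}$ is small enough in terms of $M$
and $T$, then the solution $u$ of \eqref{nlw} exists on $I$ and
$$
\sup_{t\in I}\|u[t]-\tilde u[t]\|_\cE+\|u-\tilde u\|_{S(I)}\le C(M,T)\,d .
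$$
\end{Lemma}
\Proof
Cut $I$ into a number of intervals, bounded in terms of $M$ and $T$, on which
both the length and the $S$ norm of $\tilde u$ are small. On each of them,
\eqref{str}, \eqref{G} and a continuity argument show that the error is at most
multiplied by a constant.
\End

The only obstruction to global existence is concentration, and at small scales
$W$ is almost constant. To use this, let $x_n\in\T^3$ and let $h=h_n\to0$ be
negative powers of $2$. For a function $U$ on $\R\times\R^3$, set
$$
\mathcal R_nU(t,x)=h^{-1/2}U\Big(\frac th,\frac{x-x_n}h\Big),\qquad
x-x_n\in[-\pi,\pi)^3 .
$$
Let $\zeta\in C_c^\infty(\R^3)$ equal $1$ near $0$, and
$\zeta_n=\zeta(h^{1/2}\cdot)$. For
$\phi=(\phi_0,\phi_1)\in\dot H^1\times L^2(\R^3)$, set
$$
T_n\phi=\Big(e^{W-W(x_n)}h^{-1/2}(\zeta_n\phi_0)\Big(\frac{\cdot-x_n}h\Big),\
h^{-3/2}(\zeta_n\phi_1)\Big(\frac{\cdot-x_n}h\Big)\Big).
$$
The support shrinks to a point, so the $L^2$ norm of the first component tends to
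zero. By \eqref{form}, \eqref{Y} and the continuity of $W$, the maps $T_n$ are
uniformly bounded into $\cE$, and $\|T_n\phi\|_\cE\to\|\phi\|$, the norm in
$\dot H^1\times L^2$.

\begin{Proposition}\label{p42}
Let $\phi\in\dot H^1\times L^2$ and $F\in L^1(\R;L^2(\R^3))$, and consider
$$
\partial_t^2U-\Delta U=F,\quad U[0]=\phi;\qquad
\partial_t^2U_n+A^2U_n=h^{-2}\mathcal R_nF,\quad U_n[0]=T_n\phi .
$$
Then $\|U_n-\mathcal R_nU\|_{S([-1/2,1/2])}\to0$.
\end{Proposition}
\Proof
By \eqref{str} and its Euclidean counterpart, we may assume that $\phi$ and $F$
are smooth and compactly supported. By Duhamel's formula and dominated
convergence, it is then enough to treat $F=0$ on the interval $[-1,1]$. There,
for $n$ large, $\mathcal R_nU$ is the free wave on $\T^3$ with some datum
$(z_0,z_1)$, and $T_n\phi=(e^{W-W(x_n)}z_0,z_1)$. We have $\|z_0\|_2\ls h$,
$\|z_1\|_2\ls1$ and $\|(e^{W-W(x_n)}-1)z_0\|_2=o(h)$. Both solutions are bounded
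in $S'$. By \eqref{interp} it remains to prove that
\begin{equation}\label{L6}
\sup_{|t|\le1}\|U_n(t)-\mathcal R_nU(t)\|_6\to0 .
\end{equation}
Let $\Theta=\sum_{|j|\le L}\theta(2^j\cdot)$, where $\theta\ge0$ generates a
dyadic partition of unity. Since $(1-\Theta)^2\le1-\Theta^2$, Lemma \ref{l23}
gives
$$
\|(1-\Theta(hA))T_n\phi\|_\cE^2\le\|T_n\phi\|_\cE^2-\|\Theta(hA)T_n\phi\|_\cE^2
\to\|\phi\|^2-\|\Theta(|\nabla|)\phi\|^2 .
$$
The limit tends to zero as $L\to\infty$. By the Sobolev embedding,
$(1-\Theta(hA))U_n$ is thus small in $L^\infty_tL^6_x$ for $L$ and then $n$
large. The same holds for $(1-\Theta(hA_*))\mathcal R_nU$.

Now fix $L$ and $R\ge1$, and compare $\Theta(hA)U_n$ with
$\Theta(hA_*)\mathcal R_nU$. For $|t|\le Rh$, their difference is $o(h)$ in $L^2$
by Lemma \ref{l23}, and $O(h^{-1/2})$ in $L^\infty$ by Lemma \ref{l24}. It is
therefore $o(1)$ in $L^6$. For $Rh\le|t|\le1$, we use
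$\|z_0\|_{4/3}\ls h^{7/4}$ and $\|z_1\|_{4/3}\ls h^{3/4}$. Corollary \ref{c35}
and Lemma \ref{l24} give
$$
\|\Theta(hA)U_n(t)\|_6\le C_L(R^{-1/2}+h^{1/40}),
$$
and the free wave obeys the same bound. Letting $n$, $R$ and $L$ tend to
infinity, in this order, proves \eqref{L6}.
\End

We shall use the Euclidean theory in the following form \cite{SS,BG}. For every
$\phi\in\dot H^1\times L^2(\R^3)$, the equation $\partial_t^2U-\Delta U+U^5=0$
has a unique global finite energy solution with $U[0]=\phi$ and
$U\in L^5(\R;L^{10}(\R^3))$.

\begin{Proposition}\label{p43}
For every $E_0\ge0$ there are $\tau>0$ and $M<\infty$ such that
$\|u\|_{S(I)}\le M$ for every solution $u$ of \eqref{nlw} on an interval $I$ with
$|I|\le\tau$ and $\min_IE(u[t])\le E_0$.
\end{Proposition}
\Proof
Suppose that the supremum $E_c$ of the admissible values of $E_0$ is finite. Then
there are solutions $u_n$ on intervals $I_n$ with
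$$
|I_n|\to0,\qquad\sup_{I_n}E(u_n[t])\le E_c+o(1),\qquad
\|u_n\|_{S(I_n)}\to\infty .
$$
We pass to subsequences without mention. On any subinterval $I$ of $I_n$,
\eqref{str} and \eqref{interp} give
$$
\|u_n\|_{S'(I)}\le C(E_c)+C\|u_n\|_{L^\infty(I_n;L^6)}^{1/2}\|u_n\|_{S'(I)}^{9/2}.
$$
If $u_n$ tended to zero in $L^\infty(I_n;L^6)$, a continuity argument would bound
its $S(I_n)$ norm. After translations in time we may therefore assume that
$0\in I_n$ and $\|u_n(0)\|_6\ge c>0$.

Assume first that $u_n[0]$ has a nonzero weak limit $\phi$ in $\cE$. The
Brezis--Lieb lemma \cite{BL} gives $\limsup E(u_n[0]-\phi)<E_c$. By the
definition of $E_c$ and the continuation criterion, the solutions $w_n$ of
\eqref{nlw} with data $u_n[0]-\phi$ exist on a fixed interval around $0$, and
they are bounded in $S$ there. The linear solution $U$ with datum $\phi$
satisfies $\|U\|_{S(I_n)}\to0$. By \eqref{G}, $U+w_n$ solves \eqref{nlw} up to an
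error that tends to zero in $L^1(I_n;L^2)$. Lemma \ref{l41} then bounds $u_n$ in
$S(I_n)$, a contradiction.

Assume now that $u_n[0]\rightharpoonup0$. We apply to $v=e^{-W}u_n(0)$ the
refined Sobolev inequality \cite[Chapter 2]{BCD}
$$
\|v\|_6\ls\|v\|_{H^1}^{1/3}\Big(\sup_j2^{-j/2}\|\Delta_jv\|_\infty\Big)^{2/3},
$$
where $\Delta_j$ are the Littlewood--Paley blocks. It provides points $x_n$ and
dyadic scales $h=h_n$ at which $v$ concentrates, and $h_n\to0$ because
$v\rightharpoonup0$. Thus
$$
\Big(h^{1/2}\big(e^{W(x_n)-W}u_n(0)\big)(x_n+h\,\cdot),\
h^{3/2}\partial_tu_n(0,x_n+h\,\cdot)\Big)\rightharpoonup\phi
$$
in $H^1_{loc}\times L^2_{loc}$, with $\phi\in\dot H^1\times L^2$ and
$\phi_0\neq0$. For smooth compactly supported $\phi'$, \eqref{form} and \eqref{Y}
give $\la u_n[0],T_n\phi'\ra_\cE\to\la\phi,\phi'\ra$. By density this holds for
$\phi'=\phi$. With the Brezis--Lieb lemma for the $L^6$ norm, we get
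$$
\limsup E(u_n[0]-T_n\phi)\le E_c-\tfrac12\|\phi\|^2<E_c .
$$
As before, the solutions $w_n$ with data $u_n[0]-T_n\phi$ are bounded in $S$ and
in energy on a fixed interval around $0$.

We claim that $w_n$ vanishes at the scale of the profile. Set
$$
\omega_n=e^{W(x_n+h\,\cdot)-W(x_n)},\qquad
V_n(t,x)=\omega_n(x)^{-1}h^{1/2}w_n(ht,x_n+hx).
$$
Then $\omega_n\to1$ locally uniformly, $V_n$ is bounded in
$H^1_{loc}(\R\times\R^3)$, and $V_n[0]\rightharpoonup0$ locally. For
$\psi\in C_c^\infty(\R\times\R^3)$, we test the equation of $w_n$ with
$e^{W-W(x_n)}\mathcal R_n\psi$. The term containing $Y$ tends to zero by
\eqref{Y}, so that
$$
\int_0^\infty\!\!\int\omega_n^2(\nabla V_n\cdot\nabla\psi-\partial_tV_n\partial_t\psi)
+\omega_n^6V_n^5\psi=\int\omega_n^2\,\partial_tV_n(0)\psi(0)+o(1),
$$
and similarly for negative times. By Rellich's theorem, $V_n$ converges in
$L^2_{loc}$ and almost everywhere. Its limit has finite energy, lies in
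$L^5(\R;L^{10})$ and solves the Euclidean quintic equation with zero data. It is
therefore zero. As $V_n$ is locally bounded in $L^5_tL^{10}_x$, it tends to zero
locally in $L^4_tL^8_x$.

Let $U$ be the Euclidean quintic solution with datum $\phi$. Approximating $U$ in
$L^5L^{10}$ by continuous functions with compact support, we deduce from the
claim that
$$
\big\||\mathcal R_nU|^4|w_n|+|\mathcal R_nU||w_n|^4\big\|_{L^1(I_n;L^2)}\to0 .
$$
Let $U_n$ be given by Proposition \ref{p42} with $F=-U^5$. The function
$U_n+w_n$ has datum $u_n[0]$, is bounded in $S(I_n)$, and solves \eqref{nlw} with
the error
$$
e_n=(U_n+w_n)^5-w_n^5-(\mathcal R_nU)^5-mU_n .
$$
By Proposition \ref{p42}, the previous limit and $|I_n|\to0$, we have $e_n\to0$
in $L^1(I_n;L^2)$. Lemma \ref{l41} again bounds $u_n$ in $S(I_n)$. This
contradiction ends the proof.
\End

Our main theorem follows. In its statement, $\cD=e^{W_0}H^1$ is the form domain
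of $\cH_0$.

\begin{Theorem}\label{t4}
Almost surely, for every real $(u_0,u_1)\in\cD\times L^2$, the equation
$$
\partial_t^2u+\cH_0u+u^5=0,\qquad u[0]=(u_0,u_1),
$$
has a unique solution in
$C(\R;\cD)\cap C^1(\R;L^2)\cap L^5_{loc}(\R;L^{10})$. Its energy
$\frac12\|\partial_tu\|_2^2+\frac12Q(u,u)+\frac16\|u\|_6^6$ is constant. For
every $T>0$, the map from data to solutions on $[-T,T]$ is Lipschitz on bounded
sets for these norms.

Moreover, for any random datum in $\cD\times L^2$, the solutions $u_\eps$ of
\eqref{eq} with $u_\eps[0]=(e^{W_\eps-W_0}u_0,u_1)$ converge to $u$ in
probability as $\eps\to0$, in $C([-T,T];L^6)\cap L^5([-T,T];L^{10})$.
\end{Theorem}
\Proof
On $\Omega_0$, the quantity $E(u[t])$ stays below $e^{mT}E(u[0])$ for $|t|\le T$.
Proposition \ref{p43} then bounds the $S$ norm of $u$ on $[-T,T]$, uniformly for
data in a ball. This gives global existence, and Lemma \ref{l41} gives the
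Lipschitz dependence. Since $\eta$ is arbitrary, the first part holds almost
surely. The same argument applies to $u_\eps$.

For the second part, recall that $\P(\Omega_0\cap\Omega_\eps)\ge1-2\eta$ and that
$\Xi_\eps\to\Xi_0$ in probability. It is therefore enough to prove convergence
for a fixed realization in $\Omega_0$, along a sequence $\eps\to0$ such that this
realization lies in each $\Omega_\eps$ and $\Xi_\eps\to\Xi_0$. We write $A_\eps$
and $A_0$ for the corresponding operators. Let $\tilde u_\eps$ solve
$$
\partial_t^2\tilde u_\eps+A_\eps^2\tilde u_\eps=G(u),\qquad
\tilde u_\eps[0]=u_\eps[0].
$$
We show that $\tilde u_\eps\to u$ in $C([-T,T];L^6)$. By Duhamel's formula and
dominated convergence, it suffices to treat homogeneous linear solutions. We have
$u_\eps(0)\to u_0$ in $L^2$, and $\|A_\eps u_\eps(0)\|_2\to\|A_0u_0\|_2$ by
\eqref{form}. As in the proof of \eqref{L6}, the part of the solution above a
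large fixed spectral level is thus uniformly small in $L^6$. The remaining part
converges in $L^2$ by Lemma \ref{l23} and is bounded in $L^\infty$ by Lemma
\ref{l24}, so it converges in $L^6$.

By Theorem \ref{t3}, $\tilde u_\eps$ is bounded in $S'$, and \eqref{interp} gives
$\tilde u_\eps\to u$ in $S$. Hence $G(u)-G(\tilde u_\eps)\to0$ in $L^1L^2$. The
constants of Lemma \ref{l41} are the same on all the events $\Omega_\eps$, and
that lemma shows that $u_\eps-\tilde u_\eps\to0$ in $C([-T,T];L^6)$ and in $S$.
\End

\begin{Remark}
For a defocusing nonlinearity $|u|^{p-1}u$ with $3<p<5$, the bound
$\||u|^p\|_{L^1(I;L^2)}\ls|I|^{1-p/5}\|u\|_{S(I)}^p$ gives a time of existence
that depends only on the norm of the datum. Global well-posedness then follows
from Theorem \ref{t3} and the conservation of energy, without Proposition
\ref{p43}. We do not know whether \eqref{str} remains true for $2<q\le4$.
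\end{Remark}

\end{document}
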